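# On the asymptotics of the density matrices of non-integrable gases of impenetrable bosons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the ground state of $N$ bosons on a circle, interacting through a convex pair potential comparable to $r^{-\alpha}$ with $\alpha>2$. The dipolar gas is an example. No determinant formula or Bethe ansatz is available for such systems. We prove that, at every density and coupling, all of their reduced density matrices obey an asymptotic formula of Fisher–Hartwig type, multiplicative constant included. This establishes Haldane's prediction with relative error $o(1)$, and gives the asymptotics of the occupation numbers. The main step is to show that the squared wavefunction is the density of a circular $\beta$-ensemble times a product of local factors, as proposed by Reatto and Chester.

## I. INTRODUCTION

Let $\Psi$ be the positive normalized ground state of

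$$H=-\frac12\sum_{j=1}^N\partial_j^2+\sum_{i<j}\sum_{p\in\mathbb Z}v(|x_i-x_j+pL|)\tag{1}$$

on a circle of length $L=N\ell$, and form the multiple integral

$$\rho^{(m)}_N(x;y):=\frac{N!}{(N-m)!}\int_{[0,L]^{N-m}}\Psi(x_1,\dots,x_m,\xi)\,\Psi(y_1,\dots,y_m,\xi)\,d\xi .\tag{2}$$

This is the $m$-body density matrix. We assume that $v\in C^3(0,\infty)$ vanishes at infinity and that, for some $\alpha>2$ and $c,C>0$,

$$c\,r^{-\alpha-2}\le v''(r)\le C\,r^{-\alpha-2},\qquad |v'''(r)|\le C\,r^{-\alpha-3}.\tag{3}$$

The operator is defined by its quadratic form, and the singularity of $v$ makes the bosons impenetrable. We write

$$d(x):=\frac L\pi\Big|\sin\frac{\pi x}L\Big|,\qquad \Delta(x;y):=\frac{\prod_{i<j}d(x_i-x_j)\,d(y_i-y_j)}{\prod_{i,j}d(x_i-y_j)}.\tag{4}$$

### A. Random matrix theory

For impenetrable point bosons with no further interaction, $\Psi^2$ is the eigenvalue density of the circular unitary ensemble [1, 2]. Up to explicit factors, (2) is then a Toeplitz determinant with Fisher–Hartwig singularities [3], and Widom's theorem [4] gives $\rho_N^{(m)}\sim\mathcal A^m\Delta^{1/2}$. Merging singularities were treated in [5, 6].

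In a harmonic trap one meets Hankel determinants instead. Their asymptotics were conjectured by Forrester and Frankel [7], verified for integer exponents by Garoni [8], and proved for general exponents by Krasovsky [9].

The inverse square potential leads to the circular $\beta$-ensemble [2]. Its Fisher–Hartwig asymptotics were recently obtained for all $\beta$ by Chhaibi, Méliot, Najnudel and Nikeghbali [10]. All of these results start from an explicit formula for $\Psi$.

### B. Impenetrable bosons

These formulas are expected to be universal. Reatto and Chester [11] argued that the zero-point motion of sound waves puts a Vandermonde-type factor into the ground state of a one-dimensional Bose fluid. Haldane [12] predicted the resulting power laws and expressed their exponents through the compressibility. For the dipolar gas, $v(r)=g/r^3$, there is extensive numerical support [13, 14].

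Rigorous results for non-solvable Luttinger liquids have concerned weakly interacting fermions [15]. For the Lieb–Liniger gas the amplitudes have been computed from the Bethe ansatz, under assumptions on form factor series [16]. We know of no proof of the sharp asymptotics of (2) for a non-integrable Bose gas.

### C. Asymptotics of density matrices

Let $e(\ell)$ be the thermodynamic limit of the ground state energy per particle, and put

$$K:=\frac{\pi}{\ell^2\sqrt{e''(\ell)}}.\tag{5}$$

On a circle, Haldane's theory gives the following prediction (see [17]).

**Conjecture (Haldane).** *There is a constant $\mathcal A>0$ such that, for widely separated points,*

$$\rho^{(m)}_N(x;y)=\mathcal A^m\,\Delta(x;y)^{1/(2K)}\,[1+o(1)].\tag{6}$$

We prove this for the whole class (3).

**Theorem 1.** *The function $e$ is twice differentiable, with $e''>0$. For every $\ell>0$ there is $\mathcal A>0$ with the following properties.*

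*(i) For all $m\ge1$ and $\theta>0$, (6) holds as $N\to\infty$, uniformly over sets of $2m$ points whose mutual distances are at least $\theta L$.*

*(ii) For $m=1$, (6) holds as $d(x-y)\to\infty$, uniformly in $N$.*

The reason is that the correspondence with random matrices survives the loss of integrability, with $\beta=2/K$. Label the particles in cyclic order and let $r_j$ be the gaps.

**Theorem 2.** *There are integers $k_N=o(N)$ and positive functions $f_N$ such that, with $\Psi^2$-probability tending to one,*

$$\Psi(x_1,\dots,x_N)=\prod_{i<j}d(x_i-x_j)^{1/K}\,\prod_{j=1}^Nf_N(r_{j-k_N},\dots,r_{j+k_N})\,[1+o(1)].$$

The occupation numbers $\mathcal N_k$ are the eigenvalues of $\rho_N^{(1)}$, that is, its Fourier coefficients. Since $0\le\rho_N^{(1)}\le1/\ell$, we may integrate (ii).

**Corollary.** *Fix $k\in\mathbb Z$ and put $\nu=1/(2K)$. If $K>1/2$, then*

$$\mathcal N_k\sim\mathcal A\,(2\pi)^\nu\,\frac{(-1)^k\,\Gamma(1-\nu)}{\Gamma(1-\nu/2+k)\,\Gamma(1-\nu/2-k)}\;L^{1-\nu}.\tag{7}$$

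*If $K=1/2$, then $\mathcal N_k\sim2\mathcal A\log N$. If $K<1/2$, then $\mathcal N_k$ is bounded.*

The amplitude $\mathcal A$ depends on $v$ and $\ell$, and we do not obtain a closed form for it. We do not treat the oscillating density matrices of fermions.

We regard the ordered particles as a convex random surface, a viewpoint taken for Luttinger liquids by Spohn [18]. The use of homogenization and coupled diffusions for such surfaces goes back to [19, 20]; see [21] for quantitative results. The iteration in Section III follows the idea of Armstrong and Smart [22]. We also use Pfister's two-copy argument [23] and Widman's hole filling [24].

Section II replaces (1) by a uniformly convex model, and Section III constructs a corrector. Section IV determines the long-range part of the wavefunction. Section V derives the asymptotics.

## II. A CONVEX MODEL

Order the particles and extend the labels by $x_{j+N}=x_j+L$. Write $x_j=j\ell+u_j$ and $\delta u_j=u_{j+1}-u_j$, so that $r_j=\ell+\delta u_j$. Up to a constant, the potential energy is $\sum_{j\in\mathbb Z_N}\sum_{k\ge1}v(x_{j+k}-x_j)$. Let $E$ be the ground state energy. Let $\psi$ be the ground state as a function of $u$ modulo constants, normalized in $L^2(dr_1\cdots dr_{N-1})$ and zero on unordered configurations.

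Throughout, $N$ is large and all estimates are locally uniform in $\ell$.

* We write $a\prec b$, or $a=O_\prec(b)$, if $|a|\le C(\log N)^Cb$.
* A quantity is *negligible*, and is denoted by $\varepsilon$, if it is $O(e^{-c\sqrt{\log N}})$ for some $c>0$.
* A configuration is *rigid* if $\operatorname{osc}u:=\max u-\min u\prec1$. Statements about rigid configurations hold for any fixed power of the logarithm.

Distances between labels are cyclic, and $\|\cdot\|$ is the Euclidean norm. Put $D=(\delta^*\delta)^{1/2}$. Its off-diagonal entries are the periodization of $-1/[\pi(j^2-1/4)]$, and $(\operatorname{osc}a)^2\prec\langle a,Da\rangle$.

We use four standard facts.

(a) Marginals of log-concave functions are log-concave [25]. Through Trotter's formula, a convex potential $U$ has a log-concave ground state $e^{-V}$. Its energy is convex in any parameter in which $U$ is jointly convex. Constant matrix bounds $Q_-\le\nabla^2U\le Q_+$ imply $Q_-^{1/2}\le\nabla^2V\le Q_+^{1/2}$.

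(b) Marginals of log-supermodular functions are log-supermodular [26]. Hence $\nabla^2V$ has nonpositive off-diagonal entries if $\nabla^2U$ does.

(c) A density $e^{-W}$ with $\nabla^2W\ge\Sigma^{-1}$ satisfies the concentration inequality of the Gaussian with covariance $\Sigma$.

(d) In fixed dimension, centred log-concave densities with unit covariance are bounded by $Ce^{-c|s|}$. Log-concave densities that converge weakly to a density have a common exponential bound, and converge locally uniformly off the boundary of the limiting support (see [27]).

Let $\Lambda=(\log N)^{C_*}$, where the large constant $C_*$ is fixed after Lemma 5. Changing $\Lambda$ by a bounded factor affects none of the estimates. Let $\hat v_k$ equal $v$ on $[k/\Lambda,\infty)$ and its second order Taylor polynomial at $k/\Lambda$ to the left. Put $v_k=\hat v_k$ for $k\ge2$ and $v_1(r)=\hat v_1(r)+\varpi(r-\Lambda)$. Here $\varpi$ is smooth and convex, vanishes on $(-\infty,0]$, and has $\varpi''=1$ on $[1,\infty)$. Our convex model is

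$$U(u)=\sum_{j\in\mathbb Z_N}\sum_{k\ge1}v_k(x_{j+k}-x_j),\qquad u\in\mathbb R^N,$$

with ground state $\psi_*=e^{-V}$ and energy $E_*$.

Write $Q=\nabla^2U=\delta^*\mathsf C\delta$, where $\mathsf C$ is the Hessian in the gaps. The coefficients $c_{jk}=v_k''(x_{j+k}-x_j)$ satisfy $0\le c_{jk}\prec k^{-\alpha-2}$, with Lipschitz constants $\prec k^{-\alpha-3}$. Therefore

$$\mathsf C\ge\operatorname{diag}(c_{j1})\succ1,\qquad 0\le\mathsf C_{ij}\prec(1+|i-j|)^{-\alpha},\tag{8}$$

$$\big|[(\mathsf C(r)-\mathsf C(r'))y]_i\big|\prec\|y\|_\infty\sum_l(1+|i-l|)^{-\alpha}|r_l-r_l'|.\tag{9}$$

By (a) and (b), the Hessian $A=\nabla^2V$ satisfies

$$D\prec A(u)\prec D,\qquad A_{ij}\le0\quad(i\ne j),\qquad A\mathbf 1=0.\tag{10}$$

In particular the spectral gap is $\succ1/N$. Under $\psi_*^2$ the differences $u_i-u_j$ are centred and sub-Gaussian, with variance parameter $\prec1$.

**Lemma 1.** *Let $a=\min(1,\alpha/2-1)$. Under $\psi^2$ we have $\mathbb P(r_j\notin[1/s,s])\le Ce^{-cs^a}$ for $s\ge1$. Moreover $|E-E_*|+\|\psi-\psi_*\|_{L^2}\le N^Ce^{-c\Lambda^a}$.*

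*Proof.* We treat together the original model and the intermediate one built from the $\hat v_k$, taking $s\le\Lambda$ for the latter. The energy is nonnegative, convex in $L$, and $O(N)$ at length $L/2$. Hence $E(L)-E(L+1)\le C$.

Translating a trial state by $r_0\mapsto r_0+1$ preserves the kinetic energy and increases no interaction. It follows that $H-E\ge v(r_0\vee s^{-1})-C$ as forms. Apply this to the ground state multiplied by $f=\exp[c(r_0\vee s^{-1})^{1-\alpha/2}]$. For small $c$ we get

$$\mathbb E\big[f^2(v(r_0\vee s^{-1})-C)\big]\le\mathbb Ef'^2\le\tfrac12\mathbb E\big[f^2v(r_0\vee s^{-1})\big].$$

Thus $\mathbb Ef^2\le C$, which bounds the lower tail. The upper tail follows because $r_0$ is log-concave with mean $\ell$.

All three Hamiltonians agree where every gap lies in $[1/\Lambda,\Lambda]$. Cutting the intermediate ground state off to this region gives $E\le E_*+N^Ce^{-c\Lambda^a}$, since $\hat v_k\le v_k$. Cutting off $\psi$ gives a trial state for $U$ with energy at most $E+N^Ce^{-c\Lambda^a}$. The spectral gap completes the proof. ∎

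For a symmetric matrix $Q$ with zero row sums we often use

$$\langle\eta^2z,Qz\rangle=\langle\eta z,Q\eta z\rangle+\sum_{i<j}Q_{ij}(\eta_i-\eta_j)^2z_iz_j.\tag{11}$$

Consider the ground state diffusion

$$du=-\nabla V(u)\,dt+dB.\tag{12}$$

The difference $z$ of two solutions with the same noise obeys $\dot z=-\bar Az$, where a bar denotes the average over the segment joining them. By (10) this evolution contracts $\ell^2$ and $\ell^\infty$, and $z$ converges exponentially to a constant vector. So, modulo constants, (12) has a stationary solution which is a function of the past of the noise. Comparison with it shows that $\|u(0)\|_\infty\prec1$ implies $\mathbb Eu_j(t)^2\prec1$ for $t\le N$.

The Schrödinger equation reads $\frac12|\nabla V|^2-\frac12\operatorname{tr}A=U-E_*$. Differentiating it and applying Itô's formula gives

$$d\dot z=\bar Qz\,dt+d(\text{martingale}).\tag{13}$$

This holds at each label where the two noises agree, even for solutions on rings of different sizes. Differentiating once more shows that solutions of $\dot w=-A(u(t))w$ satisfy (13) with $Q(u(t))$.

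## III. THE CORRECTOR

In this section $\mathsf C$ is evaluated along the stationary solution. A *stationary field* is an $\mathbb R^N$-valued function of the past of the noise, covariant under shifts of label and time. For such a field, $\mathsf Ef$ means $\mathbb Ef_0(0)$. Put

$$\partial\phi=(\dot\phi,\delta\phi),\qquad \mathcal E(\phi)=\mathsf E[\dot\phi^2+\delta\phi\,\mathsf C\,\delta\phi].$$

For $1\le\lambda\le\infty$ define

$$\kappa(\lambda):=\min_\Phi\mathsf E\big[\dot\Phi^2+(1+\delta\Phi)\,\mathsf C\,(1+\delta\Phi)+\lambda^{-2}\Phi^2\big],\tag{14}$$

the minimum being over stationary fields with $\Phi$ and $\dot\Phi$ square integrable. There is a unique minimizer $\Phi^\lambda$ with $\sum_j\Phi^\lambda_j=0$. Its flux

$$F^\lambda:=\big(\dot\Phi^\lambda,\ \mathsf C(1+\delta\Phi^\lambda)-\kappa(\lambda)\big)$$

has mean zero. Summing a test process over all its translates turns the Euler–Lagrange equation into

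$$\mathbb E\int\big(F^\lambda\cdot\partial\phi+\lambda^{-2}\Phi^\lambda\cdot\phi\big)\,dt=0\tag{15}$$

for adapted $\phi$ vanishing at both ends of the time interval. This persists if the filtration is enlarged by independent noise. For stationary $\phi$ it holds without the time integral.

We need two bounds on the minimizer. First, radial projection onto the ball of radius $N^3$ decreases (14), so $\|\Phi^\lambda\|\le N^3$. Second, clip the coordinates of $\Phi^\lambda$ at $\pm p\lambda$ and call the result $\Phi^{\lambda,p}$. A coordinate is changed with probability $\prec p^{-2}$, and each difference $\Phi_{j+k}-\Phi_j$ moves towards zero. So (14) increases by $O_\prec(p^{-2})$. Since the functional is quadratic,

$$\mathcal E(\Phi^{\lambda,p}-\Phi^\lambda)\prec p^{-2}.\tag{16}$$

Put $M_0=e^{\sqrt{\log N}}$. Let $\mathsf S$ be the centred moving average over about $\lambda'$ labels, where $M_0\lambda\le\lambda'\le N^{1/2}$.

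**Lemma 2.** $\mathsf E|\mathsf SF^\lambda|^2\prec(\lambda/\lambda')^{1/2}$.

*Proof.* Let $R=\sqrt{\lambda\lambda'}$. Resample the noise at the labels $|j|>2R$, and mark the resulting objects with primes.

Let $z=u'-u$, with both solutions centred at time $0$. Let $\eta$ be a cutoff equal to one on $[-R,R]$ and supported in $[-2R,2R]$. For $t\le R$ the function $G=\frac12\mathbb E\|\eta z\|^2$ is $\prec R$. By (11) and (13),

$$G''\ge\mathbb E\langle\eta z,\bar Q\eta z\rangle-O_\prec(1/R).$$

Integrate against a smooth bump of width $R$ in time. Since the gaps are jointly stationary, we get

$$\sum_{|j|<R}\mathbb E(r_j-r_j')^2\prec1/R.$$

Set $Y=(\mathsf C-\mathsf C')(1+\delta\Phi')$. By (8), (9) and (16) with $p^2=R/\lambda$,

$$\sum_{|j|\le2R/3}\mathbb EY_j^2\prec(p\lambda)^2/R+R/p^2\prec\lambda.$$

Now let $\zeta=\Phi-\Phi'$, and take $\eta$ equal to one on $[-R/4,R/4]$ and supported in $[-R/2,R/2]$. Test the difference of the two equations (15) with $\eta^2\zeta$. Using (11) and $\mathbb E\zeta_j^2\prec\lambda^2$, we find $\mathbb E\|\eta\dot\zeta\|^2+\mathbb E\|\delta(\eta\zeta)\|^2\prec\lambda$. With (8) this gives $\sum_{|j|\le R/8}\mathbb E|F_j-F_j'|^2\prec\lambda$.

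So one $F_j$, and by covariance every $F_j$, is within mean square distance $O_\prec(\lambda/R)$ of a centred function of the noise at labels within $3R$ of $j$. Independence gives $\mathsf E|\mathsf SF^\lambda|^2\prec\lambda/R+R/\lambda'$. ∎

**Proposition 1.** *The number $\kappa_N:=\kappa(\infty)$ lies in $[c,C]$ and equals $N^{-1}\partial_\ell^2E_*$. There is a stationary field $\hat\Phi$ with $|\hat\Phi_j|\le N^{1/100}$ and $\mathcal E(\hat\Phi-\Phi^\infty)=\varepsilon$. Moreover $\mathsf E|\mathsf SF^\infty|^2=\varepsilon$ for $\lambda'=N^{1/100}$.*

*Proof.* By Lemma 1 and Jensen's inequality, $\mathsf E(\mathsf C\mathbf 1)$ and $\mathsf E(1/c_{\cdot1})$ are bounded. Hence $c\le\kappa(\lambda)\le C$.

By (c) and (9), the moving averages of $\mathsf C\mathbf 1$ and $1/c_{\cdot1}$ are bounded at all labels, except with probability $N^{-100}$. Off that event, the row sums of $\mathsf S\mathsf C\mathsf S$ and $\mathsf S\operatorname{diag}(1/c_{j1})\mathsf S$ are bounded. Therefore

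$$\|\mathsf S\mathsf Cy\|^2+\|\mathsf Sy\|^2\le C\langle y,\mathsf Cy\rangle,\tag{17}$$

with no logarithmic loss. The exceptional event does not matter, since $\|\Phi^\lambda\|\le N^3$.

Let $\tau(\lambda)=\kappa(\lambda)-\kappa_N$, which equals $\mathcal E(\Phi^\lambda-\Phi^\infty)+\lambda^{-2}\mathsf E(\Phi^\lambda)^2$. Take $\lambda'=M_0\lambda$ and $\mu=M_0^2\lambda$, and put $t=\tau(\lambda)-\tau(\mu)$. Minimality of $\Phi^\mu$ gives

$$\mathcal E(\Phi^\lambda-\Phi^\mu)+\mu^{-2}\mathsf E(\Phi^\lambda-\Phi^\mu)^2\le t.$$

In particular $\mu^{-2}\mathsf E(\Phi^\mu)^2\le2t+CM_0^{-4}$. By (17) and Lemma 2, also $\mathsf E|\mathsf SF^\mu|^2\le Ct+O_\prec(M_0^{-1/2})$.

For $\phi=\Phi^\mu-\Phi^\infty$, equation (15) yields

$$\mathcal E(\phi)=\mathsf E[F^\mu\cdot\partial\phi]=\mathsf E[\mathsf SF^\mu\cdot\mathsf S\partial\phi]-\mu^{-2}\mathsf E[\Phi^\mu(1-\mathsf S^2)\phi].$$

The last term is $\prec\lambda'/\mu=1/M_0$. By (17) we conclude that $\mathcal E(\phi)\le Ct+O_\prec(M_0^{-1/2})$. Hence

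$$\tau(M_0^2\lambda)\le\frac C{1+C}\,\tau(\lambda)+O_\prec(M_0^{-1/2}).$$

Iterating $c\sqrt{\log N}$ times shows that $\tau(\lambda)=\varepsilon$ for $\lambda=N^{1/200}$. Take $\hat\Phi=\Phi^{\lambda,\lambda}$, and use (16) and Lemma 2.

Finally, consider the stationary solutions for $\ell$ and $\ell'$, driven by the same noise. Their difference, divided by $\ell'-\ell$, solves (15) with $\lambda=\infty$ and with $\bar{\mathsf C}$ in place of $\mathsf C$. The corresponding minimum is the difference quotient of $\mathbb E\,\partial U/\partial r_0=N^{-1}\partial_\ell E_*$. As $\ell'\to\ell$ with $N$ fixed, $\bar{\mathsf C}\to\mathsf C$ boundedly in probability. By (8) the minimum converges to $\kappa_N$. ∎

## IV. THE WAVEFUNCTION

Put $A^0=\sqrt{\kappa_N}\,D$ and $K_N=\pi/(\ell^2\sqrt{\kappa_N})$. We show that, at long range, $A(u)$ is close to $A^0$ for *every* rigid $u$.

**Lemma 3.** *Start (12) from a rigid configuration, and let $\dot w=-A(u(t))w$ with $w(0)=a$ and $\|a\|=1$. Then $\mathbb E\|w(T)-e^{-TA^0}a\|^2=\varepsilon$ for $N^{0.9}\le T\le N$.*

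*Proof.* First suppose that $a$ has only frequencies below $1/R$, where $R\ge N^{0.8}$. In this step we assume only $\operatorname{osc}u(0)\le N^{1/50}$. Put $\bar w=e^{-tA^0}a$ and $g=\delta\bar w$. Then

$$\int_0^\infty\|g\|^2dt\le\frac CR,\qquad \int_0^\infty\|\partial g\|^2dt+\sup_t\|g\|_\infty^2\le\frac C{R^3}.$$

Let $r^*$ be the gaps of the stationary solution with the same noise. By (10), $\int_0^\infty\mathbb E\|r-r^*\|^2dt\prec N^{1.04}$.

Define $\hat w=\bar w+\hat\Phi g$. By (8), (9) and Proposition 1,

$$\mathbb E\int_0^\infty\big\|(\dot{\hat w}-\dot{\bar w},\ \mathsf C(r)\delta\hat w-\kappa_Ng)-gF^\infty\big\|^2dt\le\varepsilon/R.$$

Indeed, the terms containing $\partial g$ cost $O_\prec(N^{0.02}R^{-3})$. Replacing $r$ by $r^*$ costs $O_\prec(N^{1.06}R^{-3})$. Replacing $\hat\Phi$ by $\Phi^\infty$ costs $\varepsilon/R$.

Let $w'$ solve the equation of $w$ with initial value $\hat w(0)$, and put $\zeta=w'-\hat w$. Test (13) for $w'$, and the equation $\ddot{\bar w}=\kappa_ND^2\bar w$, with $\zeta$. Writing $J^2=\mathbb E\int\|\partial\zeta\|^2dt$, we obtain

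$$J^2\prec\varepsilon R^{-1/2}J+\Big|\mathbb E\int gF^\infty\cdot\partial\zeta\,dt\Big|.$$

Split $\zeta=\mathsf S\zeta+(1-\mathsf S)\zeta$, with $\lambda'=N^{1/100}$. The first part contributes at most $\varepsilon R^{-1/2}J$, by Proposition 1 and the bound on $\partial g$. For the second, apply (15) to $g(1-\mathsf S)\zeta$. Only a term containing $\partial g$ remains, and it is $\prec\lambda'R^{-3/2}J$. Thus $J^2\le\varepsilon/R$. Since $\|w-w'\|\le CN^{1/100}/R$, we have

$$\mathbb E\|w(t)-\bar w(t)\|^2\le\varepsilon(1+t/R).\tag{18}$$

Now let $a$ be arbitrary. Choose $M=e^{c\sqrt{\log N}}$ so that the $\varepsilon$ in (18) is below $M^{-3}$. As $\int\langle w,Aw\rangle dt\le1/2$, there is $t_1\le T/M$ with $\mathbb E\langle w,Dw\rangle(t_1)\prec M/T$. So the part of $w(t_1)$ at frequencies above $M^2/T$ has mean square $\prec1/M$.

Except with negligible probability, $\operatorname{osc}u(t_1)\le N^{1/50}$. Apply (18) to the remaining part of $w(t_1)$, conditionally on the past at $t_1$. This gives $\mathbb E\|w(T)-e^{-(T-t_1)A^0}w(t_1)\|^2=\varepsilon$.

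Finally, $w(t_1)-a=-\int_0^{t_1}Aw\,dt$, and (10) gives $\|e^{-sA^0}A^{1/2}\|^2\prec1/s$. Hence $\|e^{-(T-t_1)A^0}w(t_1)-e^{-TA^0}a\|^2\prec t_1/T$. ∎

The next lemma carries information at time $T$ back to time zero.

**Lemma 4.** *Let $1\le T\le N$ and $b\ge N^{-2}$. Let $\omega$ be adapted, with $\omega(0)=0$, $\dot\omega(0)$ deterministic, and $d\dot\omega=Y\,dt+d(L^2\text{ martingale})$. Suppose that $\mathbb E\langle\omega,Y\rangle\ge-b^2$ and $\mathbb E\|Y\|\le N$ on $[0,T]$. Then, for $N^{-3}\le t\le T$,*

$$\|\dot\omega(0)\|^2+t^{-2}\mathbb E\|\omega(t)\|^2\prec T^{-2}\mathbb E\|\omega(T)\|^2+b^2.$$

*Proof.* Put $G=t^{-2}\mathbb E\|\omega\|^2$. Then

$$\tfrac12(t^2G')'=\mathbb E\|\dot\omega-\omega/t\|^2+\mathbb E\langle\omega,Y\rangle\ge-b^2.$$

So $G'\ge-2b^2/t$, and $G(t)\le G(T)+2b^2\log(T/t)$. Also $\|\dot\omega(0)-\mathbb E\omega(t)/t\|\le Nt$, which we use at $t=N^{-3}$. ∎

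Here is a first application. Let $u$ and $u'$ have sup norms $\prec1$, on rings of sizes $N$ and $N'\in[N/2,2N]$ with the same $\Lambda$. Suppose that they agree on $[-R,R]$, where $R\le N/4$. Run (12) from both, with the same noise on that interval. Take $\omega=\eta(u'-u)$ with a cutoff $\eta$, and $T=R$. By (11), $b^2\prec1/R$. Hence

$$\big\|\mathbf 1_{[-R/2,R/2]}\big(\nabla V_N(u)-\nabla V_{N'}(u')\big)\big\|\prec R^{-1/2}.\tag{19}$$

**Proposition 2.** *Let $u$ be rigid, and let $I,J$ be sets of labels at distance at least $R\ge N^{0.95}$. Then $\|\mathbf 1_I(A(u)-A^0)\mathbf 1_J\|\le\varepsilon/R$.*

*Proof.* Let $a$ be a unit vector supported in $J$, and let $w$ be as in Lemma 3. Take cutoffs $\eta,\eta'$ with Lipschitz constants $C/R$, such that $\eta=1$ on $I$, $\eta'=1$ within $R/4$ of the support of $\eta$, and $\eta'=0$ within $R/4$ of $J$.

Lemma 4 for $\eta'w$, with $b\prec1/R$, gives $\mathbb E\|\eta'w(t)\|^2\prec t^2/R^2+N^{-6}$ for $t\le R$.

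Put $p=-\eta'A^0a$, so that $\|p\|\le C/R$ and $\|\delta p\|\le C/R^2$. Let $y=w-tp$, $\omega=\eta y$ and $T=R/M$, with $M=e^{c\sqrt{\log N}}$. Then

$$\langle\omega,Y\rangle=\langle\eta^2y,Qy\rangle+t\langle\eta^2y,Qp\rangle.$$

Apply (11) to the first term. Pairs at distance at most $R/4$ give an expected error $\prec(MR)^{-2}$, and the other pairs give $O_\prec(R^{-\alpha-1})$. The second term is absorbed by $\langle\omega,Q\omega\rangle$, with expected error $\prec T^2/R^4$. So Lemma 4 applies with $b\prec1/(MR)$.

Three integrations by parts in the Fourier representation give $|(D^2e^{-tD})_{ij}|\le C|i-j|^{-3}$, uniformly in $t$. Hence $\|\eta(e^{-TA^0}a-Tp)\|\le CM^{-2}$. By Lemma 3, $\mathbb E\|\omega(T)\|^2\le\varepsilon+CM^{-4}$. Therefore

$$\|\eta(A-A^0)a\|=\|\dot\omega(0)\|\prec(M\sqrt\varepsilon+1/M)/R.$$

It remains to take $c$ small. ∎

From now on $M=e^{c\sqrt{\log N}}$, with $c$ so small that $\varepsilon\le M^{-100}$ in Proposition 2. Put $R_0=N/M^{10}$, and cut the ring into arcs of lengths between $R_0$ and $2R_0$. A pair of labels is *near* if it lies in one arc or in adjacent arcs, and *far* otherwise.

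Let $f(i,j)$ be a sum of boundedly many products $a_ib_j$ whose factors have sup norms $\prec1$. For rigid $u$, Proposition 2 gives

$$\sum_{\rm far}(A-A^0)_{ij}\,f(i,j)\prec M^{-80}.\tag{20}$$

Testing (10) with a plane wave of wave number about $1/(10R_0)$ gives

$$\sum_{\rm near}|A_{ij}|\,|i-j|^2\prec NR_0.\tag{21}$$

Let $g$ be a smooth, even, $L$-periodic function which equals $-K_N^{-1}\log d(x)$ when $d(x)\ge\ell R_0/10$, and whose $k$th derivative is $O(R_0^{-k})$ for $k=1,\dots,4$. Define

$$\mathcal J(u):=\sum_{i<j}g(x_i-x_j).$$

Since $(\log d)''=-d^{-2}$, on far pairs we have $\nabla^2\mathcal J=A^0+O_\prec(R_0^{-3})$.

**Proposition 3.** *There is a function $\varphi$ of $O(R_0)$ consecutive gaps such that, for all rigid $u$,*

$$V(u)=\mathcal J(u)+\sum_j\varphi(r_{j-20R_0},\dots,r_{j+20R_0})+O_\prec(M^{-70}).$$

*Proof.* Let $\Upsilon=V-\mathcal J$ and $R_1=10R_0$. Cyclic symmetry and invariance under constants give $\nabla\Upsilon(0)=0$. In this proof, $\approx$ means equality up to $O_\prec(M^{-80})$. We have

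$$\langle a,\nabla^2\Upsilon\,b\rangle=-\sum_{i<j}\Upsilon_{ij}(a_i-a_j)(b_i-b_j).$$

If the supports of $\delta a$ and $\delta b$ are more than $R_1$ apart, near pairs contribute nothing. For rigid $a,b$, (20) then shows that the sum is $\approx0$. Consequently:

(P) Up to $\approx$, the number $\langle b,\nabla\Upsilon(u)\rangle$ is unchanged if the gaps of $u$ are altered farther than $R_1$ from the support of $\delta b$.

Put $y=\delta u$. Let $\beta$ be supported in an arc $I$ of length at most $R_1$. Choose labels $k,k'$ at distance at least $3R_1$ from $I$ and from each other. Let $\delta\hat u$ equal $y$ within $R_1$ of $I$ and vanish elsewhere, except for one entry at $k'$ which makes its sum zero. Let $\delta b=\beta-(\sum\beta)\mathbf 1_k$. Define

$$\varsigma_I(y;\beta):=\langle b,\nabla\Upsilon(\hat u)\rangle.$$

By (P) and $\nabla\Upsilon(0)=0$, the choice of $k,k'$ does not matter up to $\approx$. We fix them at prescribed offsets from $I$, so that the definition is covariant under shifts.

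For an arc $I$ of length $R_1$, let $\beta_I=y\mathbf 1_I$ and $\delta b_I=\beta_I-(\sum\beta_I)\mathbf 1_0$. By (P), for $0\le s\le1$,

$$\langle b_I,\nabla\Upsilon(su)\rangle\approx\varsigma_I(sy;\beta_I)-\Big(\sum\beta_I\Big)\varsigma_{\{0\}}(sy;\mathbf 1_0).$$

Sum over all $N$ translates of $I$ and divide by $R_1$. On the left we obtain $\langle u,\nabla\Upsilon(su)\rangle$. The last term cancels, since $\sum_jy_j=0$. Integrate over $s$, and include $\Upsilon(0)/N$ in $\varphi$. ∎

## V. ASYMPTOTICS

Merge the points $x$, $y$ and $\xi$ in (2) into one cyclic sequence of $N+m$ points. The fixed points occupy *marked* labels $n_a$, $a=1,\dots,2m$. They carry signs $\sigma_a=+1$ for an $x$ and $\sigma_a=-1$ for a $y$. We take $n_1=0$ and $\sigma_1=+1$.

Write the positions as $\bar x_j+u_j$, where $\bar x_{j+1}-\bar x_j$ is $\ell/2$ for marked $j$ and $\ell$ otherwise. Let $X^\pm$ be obtained by deleting the marks of sign $\mp$. Its displacement vector is $\pi_\pm u+q^\pm$. Here $\pi_\pm$ deletes coordinates, and $q^\pm$ is a step function which jumps by $\mp\sigma_a\ell/2$ at the $a$th mark.

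Let $Z_{\mathbf n}$ be the integral of $\psi(X^+)\psi(X^-)$ over the gaps of the merged sequence. Under the normalized integrand, let $p_{\mathbf n}$ be the density of $s=(u_{n_a}-u_0)_{a\ge2}$. It is log-concave by (a). Then

$$\rho^{(m)}_N(x;y)=\ell^{-1}\sum_{\mathbf n}Z_{\mathbf n}\,p_{\mathbf n}(s_{\mathbf n}),\tag{22}$$

where $s_{\mathbf n}$ is determined by $x$ and $y$ and runs through a translate of $\ell\mathbb Z^{2m-1}$.

Starred quantities refer to $\psi_*$. For $m=1$ we write $Z_N(n)$ when $n$ unmarked labels separate the marks. Lemma 1 compares the two models only additively, so we need a rough lower bound.

**Lemma 5.** *There is $C_0$, independent of $C_*$, such that $Z_N^*(n)\ge\exp[-(\log N)^{C_0}]$ for $1\le n\le N-3$, provided that $C_*$ is large.*

*Proof.* Let $\sigma$ be a large power of $\log N$, independent of $C_*$. Let $X(t)$ be the stationary solution of (12), written in terms of positions. Let $\tilde X$ be the solution with the same noise and $\tilde x_j(0)=x_{j+1}(0)$. Put $z=\tilde X-X$, so that $z(0)=r$.

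By reversibility, an increment of $x_j$ is half the sum of increments of two Brownian motions [28]. With Lemma 1, this shows that the following event has probability at least $1-N^{-50}$:

* all gaps of $X$ and $\tilde X$ lie in $[1/\sigma,\sigma]$ for $t\le2N$;
* no particle moves more than $1/(100\sigma)$ before time $\sigma^{-3}$.

On this event $|z_j|\le\sigma$, by the contraction in $\ell^\infty$.

Let $\theta,\theta'$ be independent and uniform on $[1/3,2/3]$. Let $\chi$ be one of

$$\chi^0=\theta\mathbf 1_0,\qquad \chi^1=\theta\mathbf 1_0+\mathbf 1_{[1,n]}+\theta'\mathbf 1_{n+1}.$$

Write $\chi=\sin^2\vartheta$ with $0\le\vartheta\le\pi/2$, and extend it in time by $\vartheta(t)=e^{-\tau(t)D}\vartheta$. Here $\tau$ rises linearly to $\sigma^4$ at time $\sigma^{-3}$, and then increases at unit speed. Cut $\vartheta$ off linearly between times $N$ and $2N$. Then $\int\|\partial\vartheta\|^2dt\le\sigma^C$. Also $|\delta\chi|\le\sqrt{2/3}$ always, and $|\delta\chi|\le C\sigma^{-4}$ after time $\sigma^{-3}$. So on our event both paths

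$$X^\chi=X+\chi z,\qquad X^{1-\chi}=\tilde X-\chi z$$

have all gaps at least $1/(10\sigma)$.

For any adapted process $dY=a\,dt+dB$, Itô's formula gives

$$V(Y(0))\le\mathbb E\Big[\int_0^{2N}\big(\tfrac12\|a\|^2+U(Y)-E_*\big)dt+V(Y(2N))\ \Big|\ \text{data at time }0\Big],$$

with equality for solutions of (12). Add this inequality for $X^\chi$ and $X^{1-\chi}$, and subtract the equalities for $X$ and $\tilde X$. The terminal terms cancel.

The kinetic terms leave $-\partial_t(\chi z)\cdot\partial_t((1-\chi)z)\le\|\dot\vartheta z\|^2$. Each pair $(i,j)$ leaves an average of $v_k''$ multiplied by

$$-(\chi_iz_i-\chi_jz_j)\big((1-\chi_i)z_i-(1-\chi_j)z_j\big)\le\sin^2(\vartheta_i-\vartheta_j)\,|z_iz_j|.$$

On our event that average is at most $\sigma^Ck^{-\alpha-2}$. The complementary event contributes $o(1)$. By Markov's inequality, with probability at least $0.9$, at time zero

$$V(X^\chi)+V(X^{1-\chi})-2V(X)\le\sigma^C.$$

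The configuration $X^{1-\chi}$ arises from $X$ by inserting one point, at a place determined by $\theta$, and deleting one. For $\chi^1$, one further point is moved within its gap. On our event, the map from $(X,\theta)$ to $X^{1-\chi}$ and the deleted point is injective, with Jacobian at least $c/\sigma$. Hence $\mathbb E[\psi_*(X^{1-\chi})^2/\psi_*(X)^2]\le C\sigma^2$, the expectation being restricted to the event. So with probability at least $1/2$, for both choices of $\chi$,

$$\psi_*(X^\chi)\ge e^{-\sigma^C}\psi_*(X).$$

Finally, $X^{\chi^1}$ arises from $X^{\chi^0}$ by moving one particle past $n$ others. At fixed $\theta$, the map from $(X,\theta')$ to the merged sequence is injective, with Jacobian at least $c/\sigma$. Integration proves the lemma. ∎

Fix $C_*$ large and greater than $2C_0/a$. By Lemma 1, the integrands of $Z_{\mathbf n}$ and $Z_{\mathbf n}^*$ differ in $L^1$ by at most $N^Ce^{-c\Lambda^a}$. This is negligible relative to any fixed power of the bound in Lemma 5.

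We compute $Z^*_{\mathbf n}$ by interpolation. Define

$$W_0=2V(\pi_+u)+\pi\sum_{\sigma_a=-1}(\delta u_{n_a})^2,\qquad W_1=V(\pi_+u+q^+)+V(\pi_-u+q^-),$$

so that $\int e^{-W_0}=1$ and $\int e^{-W_1}=Z^*_{\mathbf n}$. Put $\Theta=W_1-W_0$. To study $p_{\mathbf n}$ we also allow a linear term $\Xi=\sum_bh_bu_{k_b}$, with boundedly many terms, $|h_b|\le1$ and $\sum_b h_b=0$. For $0\le t\le1$ let

$$W=W_0+t\Theta-\Xi .$$

The Hessian of $W$ satisfies (10) and (21). For rigid $u$ it also satisfies (20), with $2A^0$ in place of $A^0$. Indeed, deleting boundedly many labels changes the far sums by $O_\prec(1/R_0)$.

On the arc between two consecutive marks, the three arguments of $V$ agree, after shifting labels and adding constants. For any arc $I$, (10) gives

$$\sum_{i\in I,\,j\notin I}|A_{ij}|=\langle\mathbf 1_I,A\mathbf 1_I\rangle\prec1.$$

These two observations, and (10) again, show that

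$$\|\nabla\Theta(u)\|_1\prec1+\operatorname{osc}u,\qquad \Theta(0)\prec1.\tag{23}$$

Hence $\int e^{-W}\ge\exp[-(\log N)^C]$. Moreover

$$e^{-W}\le e^{\Xi}\big[e^{-W_0}+\psi_*(X^+)^2+\psi_*(X^-)^2\big].$$

Integrate this over dyadic shells of $\operatorname{osc}u$, using the sub-Gaussian bounds for $\psi_*^2$. We find that under $e^{-W}$ the configuration is rigid, except on an event that contributes less than any prescribed power of $1/N$ to every expectation below. We omit such events.

Call a set of marks and sites $k_b$ *separated* if its distinct elements are at least $N/(10M^3)$ apart. For separated marks and rigid $u$ we claim that

$$\Theta(u)=\frac12\sum_{a<b}\sigma_a\sigma_b\,g(\bar x_{n_a}-\bar x_{n_b})+\sum_a\Theta_{\sigma_a}(u\text{ near }n_a)+O_\prec(M^{-70}).\tag{24}$$

Here $\Theta_\pm$ depends only on the gaps within $CR_0$ of the mark. These two functions do not depend on $m$ or on the positions of the marks.

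To prove this, insert Proposition 3. The terms $\varphi$ cancel except near the marks, so it remains to treat $\mathcal J$. Let $\varrho^\pm$ and $\varrho^0$ be the counting measures of $X^\pm$ and of the configuration with displacement $\pi_+u$, each minus $dx/\ell$. Up to a common constant, $\mathcal J=\frac12\langle\varrho,g*\varrho\rangle$. Put $\bar\varrho=(\varrho^++\varrho^-)/2$ and $\mathfrak q=\varrho^+-\varrho^-$. Then $\mathfrak q$ consists of charges $\sigma_a$ at the marked points, and the contribution of $\mathcal J$ to $\Theta$ is

$$\tfrac14\langle\mathfrak q,g*\mathfrak q\rangle+\langle\bar\varrho-\varrho^0,\ g*(\bar\varrho+\varrho^0)\rangle.$$

By Taylor's formula, both $\bar\varrho$ and $\varrho^0$ act on smooth periodic $f$ as

$$\sum_jf'(j\ell)u_j+O_\prec(\|f'\|_\infty+N\|f''\|_\infty).$$

So the second term is $\prec N^2/R_0^3$. The first gives the pair terms of (24), and a constant $g(0)/4$ for each mark. This proves (24).

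Next we show that the law of the gaps near a mark is insensitive to everything far away.

**Lemma 6.** *There is $\gamma>0$ with the following property. Let $W$ and $W'$ be as above, with the same $t$ and $\Lambda$, and with particle numbers in $[N,2N]$. Suppose that their marks and linear terms coincide on $[-R,R]$, where $R\le N/4$. Let $N/M^4\le r\le R/10$. Then the two laws can be coupled so that*

$$\mathbb E\big[\operatorname{osc}_{[-r,r]}(u-u')\big]^2\prec(r/R)^\gamma .$$

*Proof.* Run the stationary diffusions $du=-\nabla W\,dt+\sqrt2\,dB$ for $W$ and $W'$, with the same noise on $[-R,R]$. Centre both configurations at each time. On the first ring, let $\hat u$ equal $u'$ on $[-R,R]$ and zero elsewhere, and put $z=\hat u-u$.

On $[-R/4,R/4]$, up to a term independent of the label,

$$\dot z=-\mathsf Mz+Y.$$

Here $\mathsf M$ is the average of $\nabla^2W$ between $u$ and $\hat u$, and $\|Y\|\prec R^{-1/2}$ by (19).

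For dyadic multiples $b$ of $r$, let $\omega_b$ be the expected mean square deviation of $z$ from its average on $[-b,b]$. We stop when this interval covers the ring. For $b\le R/8$, let $\eta$ be a cutoff equal to one on $[-b,b]$ and supported in $[-2b,2b]$. Let $f$ be $z$ minus its $\eta^2$-weighted mean.

Stationarity of $\|\eta f\|^2$ and (11) give

$$\mathcal E_b:=\mathbb E\langle\eta f,\mathsf M\eta f\rangle=\mathbb E\sum_{i<j}|\mathsf M_{ij}|(\eta_i-\eta_j)^2f_if_j+O_\prec\big(\sqrt{b/R}\big).$$

By (21), near pairs contribute $O_\prec(NR_0/b^2)$, which is within the error term. By (20), on far pairs we may replace $\mathsf M$ by $2A^0$. The sum is then at most $C\sum_jb(b^2+j^2)^{-1}\mathbb Ef_j^2$, which is bounded by $C\sum_{b'>b}(b/b')^{1/2}\omega_{b'}$.

For a lower bound on $\mathcal E_b$, keep only the far pairs in $[-b,b]$. This is allowed by the signs in (10). Use (20) again, together with $\omega_{b'}\le Cb'^{-2}\sum_{|i|,|j|\le b'}\mathbb E(z_i-z_j)^2$. Altogether,

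$$c\sum_{r\le b'\le b}\omega_{b'}-O_\prec\big(\sqrt{b/R}\big)\le\mathcal E_b\le C\sum_{b'>b}(b/b')^{1/2}\omega_{b'}+O_\prec\big(\sqrt{b/R}\big).$$

The constants $c$ and $C$ here contain no logarithms.

Multiply by $(R/b)^\gamma$, with $\gamma\le1/4$, and sum over $b\le R/8$. With $\Sigma=\sum_{b\le R/8}(R/b)^\gamma\omega_b$, this gives $c\Sigma/\gamma\le C\Sigma+O_\prec(1)$. For small $\gamma$ we get $\Sigma\prec1$, and hence $\mathcal E_r\prec(r/R)^\gamma$. Finally $(\operatorname{osc}\eta f)^2\prec\langle\eta f,\mathsf M\eta f\rangle$. ∎

**Proposition 4.** *There is $\mathcal B>0$ such that, for separated marks,*

$$Z_{\mathbf n}=\mathcal B^m\prod_{a<b}d(\bar x_{n_a}-\bar x_{n_b})^{\sigma_a\sigma_b/(2K)}\,(1+\varepsilon).\tag{25}$$

*Moreover $e''$ exists, and $\kappa_N=e''(\ell)+\varepsilon$.*

*Proof.* Write $\langle\cdot\rangle_t$ for expectation under the normalized $e^{-W}$. Then

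$$\log\int e^{-W_1+\Xi}-\log\int e^{-W_0+\Xi}=-\int_0^1\langle\Theta\rangle_t\,dt.$$

Suppose that the marks and the sites of $\Xi$ are separated. Let $h_a$ be the coefficient of $\Xi$ at the $a$th mark, possibly zero. Take $r=N/M^4$. Changing $u$ near a single mark in (23) and (24) shows that

$$|\Theta_\pm(u)-\Theta_\pm(u')|\prec\operatorname{osc}_{[-r,r]}(u-u')+M^{-70}.$$

Compare each mark with a reference system having two antipodal marks and coefficients $h_a,-h_a$. Lemma 6, with $R=N/(20M^3)$, shows that the two values of $\langle\Theta_{\sigma_a}\rangle_t$ differ by $\varepsilon$. So there are positive functions $\mathcal B_\pm$, depending on $N$ but not on the marks, such that

$$\int e^{-W_1+\Xi}=(1+\varepsilon)\prod_a\mathcal B_{\sigma_a}(h_a)\prod_{a<b}d(\bar x_{n_a}-\bar x_{n_b})^{\sigma_a\sigma_b/(2K_N)}\int e^{-W_0+\Xi}.\tag{26}$$

Take $\Xi=0$. We obtain (25) for $Z^*_{\mathbf n}$, with $K_N$ and $\mathcal B_N=\mathcal B_+(0)\mathcal B_-(0)$ in place of $K$ and $\mathcal B$. By Lemma 5, $\mathcal B_N\ge\exp[-2(\log N)^{C_0}]$. So the same formula holds for $Z_{\mathbf n}$. It also follows that $Z_{\mathbf n}^*$ and $Z_{\mathbf n}$ have normalized integrands within total variation $\varepsilon$.

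Next let $N\le N'\le2N$, $m=1$ and $1\le n\le N/M^2$, and use the same $\Lambda$ on both rings. Align the three arguments of $V$ in $\Theta$ along the long arc between the marks. They then differ by vectors supported on $n+O(1)$ labels.

Put $r=N/M$. By (19), the two functions $\Theta$ differ by $O_\prec(\sqrt{n/r})$ on rigid configurations that agree on $[-r,r]$. Lemma 6 with $R=N/4$, (23) and Lemma 5 now give

$$Z_N(n)=Z_{N'}(n)\,(1+\varepsilon),\qquad 1\le n\le N/M^2.\tag{27}$$

Both (27) and our formula for $Z_{\mathbf n}$ hold at $n\approx N/M^3$ and at $n\approx N/M^2$. Comparing them shows that $K_N-K_{N'}$ and $\log(\mathcal B_N/\mathcal B_{N'})$ are negligible. Negligible errors are summable over dyadic $N$. Hence $\kappa_N$ and $\log\mathcal B_N$ converge with negligible errors, locally uniformly in $\ell$.

By Lemma 1, $E_*/N\to e$. By Proposition 1, $\partial_\ell^2E_*/N=\kappa_N\ge c$. So $e''=\lim\kappa_N>0$, and $K_N=K+\varepsilon$. ∎

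*Proof of Theorem 2.* We have $\nabla\mathcal J(0)=0$ and $\sum_j|g''(j\ell)|\le C/R_0$. Hence $\mathcal J(u)-\mathcal J(0)\prec M^{10}$ for rigid $u$. We may take the constant $c$ in $M$ as small as we like. So we can replace $K_N$ by $K$ in Proposition 3, at the cost of a constant and a negligible error.

For rigid ordered configurations, $g+K^{-1}\log d$ vanishes on pairs of labels more than $R_0$ apart. Its contribution can therefore be included in $\varphi$. Finally, by Lemma 1, with probability tending to one $u$ is rigid and $\psi/\psi_*=1+o(1)$. ∎

*Proof of Theorem 1.* Suppose first that the $2m$ points are at least $L/M^{5/2}$ apart. This covers (i). We evaluate (22) in four steps.

*Distant labels.* Under $\psi^2$, any bounded number of distinct differences $u_j-u_0$ have a centred log-concave density. Its covariance is $\prec1$ by Lemma 1. It is bounded below by the Cramér–Rao inequality, since the kinetic energy per particle is bounded. By (d), the density is at most $C\exp[-|s|/(\log N)^C]$.

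Apply this in $X^+$ to the marks and to the neighbours of the deleted marks, and use the Cauchy–Schwarz inequality in $\xi$. The terms of (22) in which $|s_{\mathbf n}|$ exceeds a high power of $\log N$ are then smaller in total than any prescribed power of $1/N$. The remaining $\mathbf n$ lie within $O_\prec(1)$ of a fixed $\mathbf n_0$. For them, (25) gives

$$Z_{\mathbf n}=\mathcal B^m\Delta(x;y)^{1/(2K)}(1+\varepsilon).$$

*Dependence on the labels.* Let $\mathcal L(\mathbf k)$ be the expectation of $\exp\sum_bh_bu_{k_b}$ under $\psi_*^2$, for separated sites. Place two marks of opposite sign on either side of one site $k_b$, keeping everything separated.

By (26), $\int e^{-W_1+\Xi}/\int e^{-W_1}$ equals $(1+\varepsilon)\mathcal L$, evaluated at the labels which the sites have in $X^+$. Reversing both signs leaves $W_1$ unchanged, so the same is true for $X^-$. The two labellings differ by moving $k_b$ one step relative to the other sites. Thus such a step changes $\mathcal L$ by a factor $1+\varepsilon$.

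Now apply (26) with $\Xi$ supported on the original marks. There $\int e^{-W_0+\Xi}$ equals $\mathcal L$ times a Gaussian factor independent of $\mathbf n$. We conclude that, near the origin, the Laplace transforms of all the remaining $p^*_{\mathbf n}$ agree up to factors $1+\varepsilon$. The neighbourhood does not depend on $N$.

*Spreading.* Let $f_a$ equal one within $N/M^4$ of $n_a$, vanish beyond $N/M^3$, and be affine in the logarithm of the distance in between. By (20) and (21),

$$\langle f_a,\nabla^2W_1f_a\rangle\le C/\log M$$

on rigid configurations. Apply the Cramér–Rao inequality to shifts along linear combinations of the $f_a$ with $a\ge2$. It shows that the covariance of $p^*_{\mathbf n_0}$ is at least $c\log M$, which tends to infinity.

*Summation.* Make the affine change of variables which gives $p^*_{\mathbf n_0}$ mean zero and unit covariance. By (d), along subsequences it converges to a log-concave density. By the second step, all the remaining $p^*_{\mathbf n}$ converge weakly to the same limit, uniformly in $\mathbf n$. So do the $p_{\mathbf n}$, which are close to them in total variation.

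In the new variables, the mesh of the lattice of the $s_{\mathbf n}$ tends to zero. Since the $p_{\mathbf n}$ are log-concave, (d) allows us to pass to the limit in the Riemann sum:

$$\ell^{2m-1}\sum_{\mathbf n}p_{\mathbf n}(s_{\mathbf n})\to1.$$

This proves (6), with $\mathcal A=\mathcal B/\ell^2$.

It remains to prove (ii) for $y=0$ and $0<x<L/M^{5/2}$, with $x\to\infty$. Choose $N_0\le N$ with $x\asymp N_0/M(N_0)^{5/2}$. Pass from $N_0$ to $N$ through sizes growing by factors of at most two, with the errors summing to $o(1)$.

By (27), $Z_N(n)=Z_{N_0}(n)[1+o(1)]$ uniformly for $n\asymp x$. By Lemma 6, the corresponding laws $p_n$ are within $o(1)$ in the Lévy–Prokhorov metric. The same holds for the laws of $x_n-x_0$ under $\psi^2$. These last are log-concave, so they have exponential tails on the scale $(\log N_0)^C$, uniformly in $N$.

Let $n_\pm$ be the integers nearest $x/\ell\pm(\log N_0)^{C'}$, with $C'$ large. By the Cauchy–Schwarz inequality, the labels outside $[n_-,n_+]$ contribute to (22) at most

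$$\ell^{-1}\,\mathbb P\big(x_{n_+}-x_0<x\ \text{ or }\ x_{n_-}-x_0>x\big)^{1/2}.$$

This is smaller than any power of $1/x$. For the other labels, the summation step applies with the normalization taken from the ring of size $N_0$. Since $d(x)/x\to1$ on both rings, (ii) follows. ∎
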